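\documentclass[a4paper,10pt]{amsart}
\usepackage{times}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{esint}
\usepackage{mathrsfs}
\usepackage[left=3.1cm,right=3.1cm,top=4cm,bottom=3cm]{geometry}
\usepackage[citecolor=blue,colorlinks=true]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Rn}{\mathbb{R}^{n}}
\newcommand{\RN}{\mathbb{R}^{N}}
\newcommand{\mm}{\mathbb{M}}
\newcommand{\WW}{\mathrm{W}}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\CC}{\mathrm{C}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Leb}{\mathscr{L}^{n}}
\newcommand{\Fb}{\overline{\mathscr{F}}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\BV}{BV}
\DeclareMathOperator{\cof}{cof}
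\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Regularity without a Gap Condition]{Regularity for quasiconvex problems \\ without a gap condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove $\eps$-regularity and partial regularity for relaxed minimizers of strongly quasiconvex integrals
$$
u \mapsto \int_{\Omega} \! F(\nabla u(x)) \, \dd x , \qquad u \colon \Omega \subset \Rn \to \RN ,
$$
of $(p,q)$ growth, $p \geq 1$, with no upper bound on $q$. Instead we require the growth to be isotropic, as it is when $F$ is comparable to an increasing, doubling function of the numbers $1+\lambda_i$, where $\lambda_i$ are the singular values. For $n=2$ nothing more is needed. For $n=3$ it suffices that $F$ dominates the $2\times 2$ minors, and for $n \geq 4$ that it dominates a power $p>n-2$ of the gradient and of these minors. Without isotropy the conclusion fails. We construct minimizers that are singular at every point, for polyconvex integrands with $p>n$ and for a frame-indifferent stored energy covered by the existence theory of nonlinear elasticity.
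\end{abstract}

\maketitle

The regularity theory for quasiconvex integrals is built on one construction: a minimizer is cut off across an annulus, and the energy spent in doing so is bounded in terms of the energy already present there. If the integrand grows like $|z|^p$ in some directions and like $|z|^q$ in others, the cost of the cut-off is usually estimated through the upper bound. This leads to a \textit{gap condition} that keeps $q$ close to $p$. For linear growth from below it is the condition $q<\tfrac{n}{n-1}$ of \textsc{Gmeineder \& Kristensen} \cite{GK0}. Many of the energies that motivate the theory lie far outside such a range. On $3 \times 3$ matrices, for instance, $|z|^{p}+|\cof z|^{p}+|\det z|^{p}$ has $(p,3p)$ growth.

Let $\Omega \subset \Rn$ be open and bounded, $n \geq 2$, let $\mm := \R^{N \times n}$, and for $u \colon \Omega \to \RN$ put
\begin{equation}\label{I}
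\I [u,\Omega] := \int_{\Omega} \! F(\nabla u) \, \dd x .
\end{equation}
We show that the gap condition can be dropped when the growth of $F$ is isotropic, subject to a coercivity condition that is void in two dimensions and mild in three. We also show that polyconvexity and coercivity are no substitute for isotropy. The set-up and the results come first, and the proofs take up the rest of the paper.
\bigskip

\noindent
\textbf{The variational problem and existence of minimizers.}
We write $|\cdot|$ for euclidean norms, $\|\cdot\|$ for operator norms, and $\wedge^{j}z$ for the matrix of $j\times j$ minors of $z$. Let $F \colon \mm \to [0,\infty)$ be continuous with \textit{$(1,q)$ growth},
\begin{equation}\label{1q}
c_{1}|z|-c_{2} \leq F(z) \leq c_{3}(1+|z|)^{q} \quad \forall z \in \mm ,
\end{equation}
where $c_i>0$ and $q \geq 1$ is arbitrary. Following \textsc{Marcellini} \cite{Ma1}, one extends (\ref{I}) to $\BV$ by relaxation. This can be done with or without a boundary datum $g \in \WW^{1,q}(\Rn,\RN)$:
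\begin{align*}
\Fb_{g}[u] &:= \inf \Big\{ \liminf_{j\to\infty} \I[u_j,\Omega] \colon u_j \in \WW^{1,q}_{g}(\Omega,\RN),\ u_j \to u \text{ in } \LL^{1} \Big\},\\
\Fb[u] &:= \inf \Big\{ \liminf_{j\to\infty} \I[u_j,\Omega] \colon u_j \in \WW^{1,q}_{\loc}(\Omega,\RN),\ u_j \to u \text{ in } \LL^{1}_{\loc} \Big\}.
\end{align*}
Here $\WW^{1,q}_{g} := g+\WW^{1,q}_{0}$. Up to an additive constant, $\Fb_g$ is the first order case of the functional in \cite{GK0}. For $q \geq \tfrac{n}{n-1}$ the relaxation need not be subadditive in the domain \cite{AD}, and so we localize along approximating sequences.

Call a smooth map $u$ \textit{$\eta$-minimal} on a ball $B$ if $\I[u,B] \leq \I[u+\varphi,B]+\eta$ for all Lipschitz maps $\varphi$ with compact support in $B$. Call $\bar u \in \BV_{\loc}(\Omega,\RN)$ a \textit{relaxed minimizer}, generated by $(u_j) \subset \CC^{\infty}(\Omega,\RN)$, if $u_j \to \bar u$ in $\LL^{1}_{\loc}$ and if, on each ball $B \Subset \Omega$, the energies $\I[u_j,B]$ are bounded and $u_j$ is $\eta_j$-minimal with $\eta_j \to 0$. This notion covers both relaxations. For $u \in \BV_{\loc}$ we denote by $\nabla u$ the density of $Du$ with respect to $\Leb$.

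\begin{proposition}\label{prop:relax}
Let $F \geq 0$ be continuous and satisfy (\ref{1q}).
\begin{itemize}
\item[(a)] $\Fb_g$ has minimizers on $\BV(\Omega,\RN)$, and each of them is a relaxed minimizer.
\item[(b)] If $\Fb[\bar u]<\infty$, and $\Fb[\bar u] \leq \Fb[w]$ for all $w \in \BV_{\loc}$ such that $w-\bar u$ has compact support in $\Omega$, then $\bar u$ is a relaxed minimizer.
\item[(c)] If $F$ satisfies (H1)--(H4) below, then $\Fb_g[u] \geq \Fb[u] \geq \int_{\Omega} F(\nabla u)\,\dd x$ for all $u \in \BV(\Omega,\RN)$. In particular, both functionals agree with $\I[\cdot,\Omega]$ on $\WW^{1,q}_{g}$.
\end{itemize}
\end{proposition}
\bigskip

\noindent
\textbf{Regularity of minimizers.}
Let $E(z) := \sqrt{1+|z|^{2}}-1$. We call $F$ \textit{strongly quasiconvex} if for each $m>0$ there is $\ell_m>0$ such that
\begin{equation}\label{sqc}
\int_{\Rn} \! \bigl( F(z+\nabla\varphi)-F(z) \bigr) \, \dd x \geq \ell_m \int_{\Rn} \! E(\nabla\varphi) \, \dd x
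\end{equation}
for all $|z| \leq m$ and all $\varphi \in \CC^{\infty}_{c}(\Rn,\RN)$. This holds if $F-\ell E$ is quasiconvex for some $\ell>0$, as assumed in \cite{GK0}. We say that $F$ has \textit{isotropic growth} if, for some constant $C$ and all $z \in \mm$,
\begin{equation}\label{iso}
F(L_{1}zL_{2}+\xi) \leq C\bigl(1+F(z)\bigr) \quad \text{whenever } \|L_1\|,\ \|L_2\|,\ \|\xi\| \leq 2 ,
\end{equation}
where $L_1 \in \R^{N\times N}$, $L_2 \in \R^{n \times n}$ and $\xi \in \mm$. This is a condition on the size of $F$ only, and $F$ itself need have no symmetry. Let $\lambda_1 \geq \dots \geq \lambda_n \geq 0$ be the singular values of $z$. Since $\lambda_i(L_1zL_2+\xi) \leq 4\lambda_i(z)+2$, condition (\ref{iso}) holds whenever
$$
1+F(z) \approx \Phi(1+\lambda_1,\dots,1+\lambda_n)
$$
with $\Phi$ nondecreasing in each variable and $\Phi(2\,\cdot) \leq C\Phi$. The sign $\approx$ means that the ratio of the two sides lies between positive constants. Standard growth is the case in which $\Phi$ is a power of its first variable. We shall see that (\ref{sqc}) and (\ref{iso}) imply (\ref{1q}) for some $q$.

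\begin{theorem}\label{thm:main}
Assume that $F \colon \mm \to [0,\infty)$ satisfies
\begin{itemize}
\item[(H1)] $F$ is $\CC^{2}$,
\item[(H2)] $F$ has isotropic growth,
\item[(H3)] $F$ is strongly quasiconvex,
\item[(H4)] if $n=3$, then $|\wedge^{2}z| \leq C(1+F(z))$; if $n \geq 4$, then $|z|^{p}+|\wedge^{2}z|^{s} \leq C(1+F(z))$ for some $p>n-2$ and $s=\tfrac{p}{p-n+3}$.
\end{itemize}
Then for each $m>0$ there is $\eps_m>0$, depending only on $m$ and $F$, with the following property. Let $\bar u$ be a relaxed minimizer generated by $(u_j)$. If $B_r(x_0) \Subset \Omega$ and $z \in \mm$ satisfy
\begin{equation}\label{small}
|z| \leq m \quad \text{and} \quad \liminf_{j \to \infty} \fint_{B_r(x_0)} \! \min\{1,|\nabla u_j-z|^{2}\} \bigl(1+F(\nabla u_j)\bigr) \, \dd x < \eps_m ,
\end{equation}
then $\bar u$ is $\CC^{1,\alpha}_{\loc}$ on $B_{r/2}(x_0)$ for all $\alpha<1$, and it minimizes $\I$ there under compactly supported Lipschitz variations.

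Moreover, for almost every $x_0 \in \Omega$ condition (\ref{small}) holds with suitable $m$, $z$ and $r$. Hence there is a relatively closed set $\Sigma_{\bar u} \subset \Omega$ with $\Leb(\Sigma_{\bar u})=0$, off which $\bar u$ is locally $\CC^{1,\alpha}$ for all $\alpha<1$. If $F$ is $\CC^{\infty}$, then so is $\bar u$ off $\Sigma_{\bar u}$.
\end{theorem}

In (H4) we have $s \leq p$, and $s=p/2$ when $p=n-1$. Thus (H4) holds in particular when $|z|^{n-1} \leq C(1+F(z))$. In the physical dimensions it can be omitted for all growth of power type.

\begin{corollary}\label{cor}
Let $n \in \{2,3\}$ and let $F \geq 0$ be $\CC^2$ and strongly quasiconvex. Assume that, for some finite set $\mathcal{A} \subset [0,\infty)^{n}$,
\begin{equation}\label{power}
1+F(z) \approx \sum_{a \in \mathcal{A}} \, \prod_{i=1}^{n} (1+\lambda_i)^{a_i}.
\end{equation}
Then the conclusions of Theorem \ref{thm:main} hold.
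\end{corollary}

The model integrands are
\begin{equation}\label{model}
F(z) = \sum_{j=1}^{\min\{n,N\}} \bigl(1+|\wedge^{j}z|^{2}\bigr)^{p_j/2}, \qquad p_1 \geq p_2 \geq \dots \geq 1 ,
\end{equation}
to which one may add any nonnegative quasiconvex $\CC^2$ integrand of no larger growth. They satisfy (\ref{power}), because $\prod_{i \leq j}(1+\lambda_i) \approx 1+\sum_{i\leq j}|\wedge^{i}z|$. All such exponents are covered when $n \leq 3$, and $p_2>n-2$ suffices when $n \geq 4$. The area integrand for $n=N=2$ also satisfies (H1)--(H4), although its relaxation is not a measure \cite{AD}.

Our second theorem shows that (H2) cannot be traded for polyconvexity. Let $\Omega_0 := B' \times (0,1)$, where $B'$ is the unit ball of $\R^{n-1}$. Call a map \textit{nowhere Lipschitz} if it is not Lipschitz on any nonempty open subset of $\Omega_0$.

\begin{theorem}\label{thm:counter}
\textup{(a)} Let $n \geq 3$, $N \geq n-1$ and $n<p<(n-1)^{2}$. There are a smooth polyconvex integrand $F \geq |\cdot|^{p}$ satisfying (\ref{1q}), (H3) and (H4), and a map $g \in \WW^{1,p}(\Omega_0,\RN)$, such that both $\I[\cdot,\Omega_0]$ and $\Fb$ attain a finite minimum on $\WW^{1,p}_{g}$, and all their minimizers are nowhere Lipschitz. Those of $\Fb$ are relaxed minimizers.

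\textup{(b)} Let $n=N=3$, let $F(z)=\infty$ for $\det z \leq 0$, and otherwise let
$$
F(z) = |z|^{2}+|\cof z|^{3/2}+\det z-\log\det z+|ze_1\times ze_3|^{12}+|ze_2\times ze_3|^{12}.
$$
There is a bounded map $g \in \WW^{1,2}(\Omega_0,\R^3)$, injective off a null set, such that $\I[\cdot,\Omega_0]$ attains a finite minimum on $\WW^{1,2}_{g}$, and all minimizers are nowhere Lipschitz.
\end{theorem}

The minimizers in (a) are H\"older continuous. The energy in (b) is frame-indifferent and satisfies the hypotheses of the existence theorem of \textsc{Ball} \cite{Ball1}, in the form due to \textsc{M\"uller, Qi \& Yan} \cite{MQY}. Those hypotheses therefore do not imply interior partial regularity; compare the discussion of regularity in \cite{Ball2}. The boundary data in both examples are rough, and in (b) they are discontinuous.

Under standard growth, partial regularity is due to \textsc{Evans} \cite{Ev} and \textsc{Acerbi \& Fusco} \cite{AF}; see \cite{DLSV} for Orlicz growth and \cite{GK1} for linear growth. Relaxed minimizers under $(p,q)$ growth were first treated by \textsc{Schmidt} \cite{Sch}, who built on the measure representation of \textsc{Fonseca \& Mal\'y} \cite{FM}. The range $1 \leq p \leq q<\min\{\tfrac{np}{n-1},p+1\}$ was reached in \cite{GK2}. Larger gaps have been handled for polyconvex integrands of special form, with the integral defined pointwise. \textsc{Fusco \& Hutchinson} \cite{FH} treat energies like (\ref{model}) with a common exponent $p>n-1$, $p \geq 2$, and \cite{EM,Ha,CP} contain further results of this kind. Theorem \ref{thm:main} needs no polyconvexity and, for relaxed minimizers, lowers the threshold from $n-1$ to $n-2$. Singular points can occur even for $n=2$ and quadratic growth \cite{GT}. We obtain no bound on the dimension of $\Sigma_{\bar u}$ like the one now known under standard growth \cite{DKMS}. We also leave open the higher order case, and whether (H4) can be weakened.

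The proof rests on the following observation. A map of bounded energy on a sphere may be arbitrarily large, but it stays within bounded distance of a map that factors through a tree. That map can be contracted inside the tree. The contraction has a gradient of rank one, and along rank-one lines $F$ is convex. Trees made from the level sets of a distance function are familiar from the study of the width of surfaces \cite{Gr,Gu}. We use them in an extension over successive skeleta, as is done for harmonic maps \cite{Lu}. Evans' argument then gives a hybrid inequality in the sense of \textsc{Hardt, Kinderlehrer \& Lin} \cite{HKL}. Conditions related to (\ref{iso}) appear in \cite{Ma1,Ball2}. The idea behind Theorem \ref{thm:counter}, that a stiff direction can carry a singularity along a line, comes from the convex examples of \textsc{Giaquinta} \cite{Gi} and \textsc{Marcellini} \cite{Ma2}.
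\bigskip

\noindent
\textbf{Preliminary estimates.}
In this part and the next three we assume (H1)--(H4), with $p=s=1$ when $n \leq 3$. Hypothesis (H4) is used only in the proof of Lemma \ref{lem:fill}. Constants $c$ depend on $n$, $N$ and $F$, and further dependencies are indicated.

For a linear map $\zeta \colon V \to \RN$ on a euclidean space $V$ of dimension at most $n$, put
$$
W(\zeta) := 1+\max\bigl\{F(\zeta L) \colon L \colon \Rn \to V \text{ linear},\ \|L\| \leq 1\bigr\}, \qquad H(\zeta) := \min\{1,|\zeta|^{2}\}\,W(\zeta).
$$
By (\ref{iso}), $W \approx 1+F$ on $\mm$. Iterating (\ref{iso}) gives the upper bound in (\ref{1q}) and the first of the estimates
\begin{equation}\label{WH}
W(L_1\zeta L_2+\xi) \leq c(m)W(\zeta), \qquad H(L_1\zeta L_2+\xi) \leq c(m)\bigl(H(\zeta)+|\xi|^{2}\bigr),
\end{equation}
valid for $\|L_1\|,\|L_2\|,\|\xi\| \leq m$. The second follows on distinguishing $|\zeta| \leq 1$ from $|\zeta|>1$. In particular, the integrand in (\ref{small}) is comparable to $H(\nabla u_j-z)$, with constants $c(m)$.

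By mollification, (\ref{sqc}) holds for Lipschitz $\varphi$ with compact support. It makes $F$ quasiconvex, hence convex along rank-one lines. Let $e := e_1\otimes e_1$ and $\phi(t) := F(te)+F(-te)$. Then $\phi$ is even and convex. Testing (\ref{sqc}) at $z=0$ with sawtooth maps of gradient $\pm te$ gives $\phi(t) \geq 2\ell_1E(t)$. The function
$$
\Psi(t) := E(t)+\bigl(\phi(t)-\phi(1)\bigr)_{+}, \qquad t \geq 0,
$$
is therefore convex and increasing, comparable to $t^2$ on $[0,1]$, and comparable to $1+\phi$ on $[1,\infty)$. For every $\zeta$ we can write $\pm|\zeta|e=L_1\zeta L_2$ with $\|L_i\| \leq c$, and if $\zeta$ has rank one this relation can be reversed. Hence
\begin{equation}\label{Psi}
\Psi(2t) \leq c\Psi(t), \qquad E(\zeta) \leq \Psi(|\zeta|) \leq cH(\zeta), \qquad H(\zeta) \leq c\Psi(|\zeta|) \ \text{ if } \operatorname{rank}\zeta \leq 1 .
\end{equation}
This contains the lower bound in (\ref{1q}).

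For $|z| \leq m$ let $G_z(\xi) := F(z+\xi)-F(z)-F'(z)[\xi]$. Then
\begin{equation}\label{G}
|G_z| \leq c(m)H, \qquad |G_z'| \leq c(m)W, \qquad \int \! H(\nabla\varphi)\,\dd x \leq c(m)\int \! G_z(\nabla\varphi)\,\dd x
\end{equation}
for all compactly supported Lipschitz maps $\varphi$. The first bound follows from Taylor's formula for $|\xi| \leq 1$, and from (\ref{WH}) and (\ref{Psi}) for $|\xi|>1$. For the second, convexity in each matrix entry gives $|F'(\xi)| \leq c\max_{|\xi'|\leq 1}F(\xi+\xi') \leq cW(\xi)$. For the third, note that $H \leq c(m)(G_z+c'E)$ pointwise if $c'=c'(m)$ is large. This is clear for $|\xi| \leq 1$, and for $|\xi|>1$ it follows from $W(\xi) \leq c(m)(1+F(z+\xi))$. Now integrate and use (\ref{sqc}).
\bigskip

\noindent
\textbf{Filling spheres through trees.}
Let $1 \leq k \leq n-1$, let $B$ be the closed unit ball of $\R^{k+1}$, and let $S=\partial B$. Gradients and integrals on $S$, and later on simplices, are the tangential and surface ones.

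\begin{lemma}\label{lem:width}
Let $U$ be a smooth embedding of $S$ into a euclidean space, and let $d$ be the Riemannian distance it induces on $S$. Assume that $\int_S|\nabla U|^{p} \leq \Lambda$ and, if $k \geq 2$, that $\int_S|\wedge^{2}\nabla U|^{s} \leq \Lambda$. Then there is $D=c(\Lambda) \geq 1$ with the following property. For all $x_* \in S$ and $t>0$, the boundary of each component of $\{d(x_*,\cdot)>t\}$ has $d$-diameter at most $D$.
\end{lemma}

\begin{proof}
For $k=1$ the whole circle has length at most $c(\Lambda)$. Let $k \geq 2$ and $\rho := d(x_*,\cdot)$. Let $x$ and $x'$ lie on the boundary of a component of $\{\rho>t\}$, with $\delta := d(x,x')>0$. Note that $\delta \leq 2t$.

\textit{Step 1. A loop.} Define $f \colon S \to \R^2$ by $f := (t-\rho,\,d(x,\cdot))$. Both components of $f$ are $1$-Lipschitz for $d$. Let $\gamma$ be the loop formed by a shortest path from $x$ to $x_*$, a shortest path from $x_*$ to $x'$, and a path from $x'$ to $x$ in $\{\rho>t-\delta/4\}$. Along the first piece, $f$ runs once through the segment from $(0,0)$ to $(t,t)$. Along the second, $f_1=d(x',\cdot)$, so that $f_1+f_2 \geq \delta$. Along the third, $f_1<\delta/4$. Thus $f\circ\gamma$ avoids the triangle $\{\delta/4<y_1<y_2<\delta-y_1\}$, and it crosses the downward vertical ray from any point of the triangle exactly once. The triangle contains a disc $\Delta$ of radius $\delta/10$, around which $f\circ\gamma$ has winding number $\pm1$. Consequently
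\begin{equation}\label{cover}
\Delta \subset f(Y) \quad \text{for every simply connected set } Y \subset S \text{ containing } \gamma .
\end{equation}
Put $J := |\wedge^{2}\nabla U|$. By the area formula, the image under $f$ of a smooth surface in $S$ has measure at most the integral of $J$ over that surface. For $k=2$ we take $Y=S$ and obtain $\delta \leq c(\Lambda)$. From now on let $k \geq 3$, so that $p>k-1$, and assume $\delta>10$.

\textit{Step 2. A simply connected set.} Project the faces of $[-1,1]^{k+1}$ and their dyadic subcubes radially to $S$, and apply a rotation $\theta \in \mathrm{SO}(k+1)$ to be chosen later. We call the resulting closed sets cubes. We count $S$ itself as the cube of generation $0$, with the projected faces as its children. For a cube $Q$, let $Q^{\partial}$ be the union of the boundaries of its children, and let $Q^{(2)}$ be the union of their two-dimensional faces. Then $Q^{\partial}$ is connected, $Q^{(2)}$ is simply connected, and $Q^{(2)} \subset Q^{\partial}$. Call $Q$ \textit{wild} if $\diam f(Q^{\partial})>1$.

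Let $Q_0$ be a cube of maximal generation containing $\gamma$. Let $\mathcal{Q}$ consist of $Q_0$ and those of its descendants that meet $\gamma$. If $Q \in \mathcal{Q}$, then $\gamma$ meets a child of $Q$ without being contained in it, and so $\gamma$ meets $Q^{\partial}$. Fix a generation $j_1$, beyond that of $Q_0$, whose cubes all satisfy $\diam f(Q) \leq 1$. Let $Y$ be the union of the sets $Q^{(2)}$ for $Q \in \mathcal{Q}$ of generation less than $j_1$, together with the cubes in $\mathcal{Q}$ of generation $j_1$. Then $\gamma \subset Y$.

To see that $Y$ is simply connected, start from $Q_0^{(2)}$ and add the remaining pieces one at a time, in order of generation. When the piece belonging to $Q$ is added, the two-dimensional faces of $Q$ are already present, because its parent lies in $\mathcal{Q}$. The new piece meets the preceding union in the union of these faces and of its intersections with pieces of the same generation. Each such intersection, if nonempty, is connected and contains a vertex of $Q$. So the new piece is attached along a connected polyhedron, and van Kampen's theorem applies.

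All pieces of $Y$, other than the sets $Q^{(2)}$ with $Q$ wild, are mapped to within distance $1$ of $f(\gamma)$. Hence (\ref{cover}) gives
\begin{equation}\label{wild}
\pi\Bigl(\frac{\delta}{10}-1\Bigr)^{2} \leq \sum_{Q \text{ wild}} \int_{Q^{(2)}} \! J .
\end{equation}

\textit{Step 3. Averaging.} We bound the mean $\mathbb{E}$ of the right-hand side over $\theta$. Write $\ell=2^{-j}$, and let $\omega_j$ be the number of wild cubes of generation $j$. The $i$-dimensional faces of generation $j+1$ have total measure at most $c\ell^{i-k}$. By rotation invariance, the mean of the integral of a function $\chi \geq 0$ over these faces is at most $c\ell^{i-k}\int_S\chi$.

Fix $p_0 \in (k-1,p)$. A wild cube of generation $j$ has a child $Q'$ with $\diam f(\partial Q') \geq 1/c$. Morrey's inequality on $\partial Q'$ gives $\fint_{\partial Q'}|\nabla U|^{p_0} \geq \ell^{-p_0}/c$. This remains true, with half the constant, if we discard the set where $|\nabla U| \leq 1/(c'\ell)$ for a large constant $c'$. Therefore
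$$
\mathbb{E}\,\omega_j \leq c\,\ell^{p_0-k}\int_{\{c'|\nabla U|>1/\ell\}} |\nabla U|^{p_0}, \qquad \text{and so} \qquad \sum_j \ell^{k-p}\,\mathbb{E}\,\omega_j \leq c\int_S |\nabla U|^{p}.
$$
In generation $j$ we split $J$ at the level $\ell^{k-2-p}$. This gives
$$
\mathbb{E}\sum_{Q \text{ wild}} \int_{Q^{(2)}} \! J \leq c\sum_j \ell^{k-p}\,\mathbb{E}\,\omega_j+c\sum_j \ell^{2-k}\int_{\{J>\ell^{k-2-p}\}} \! J \leq c\int_S \Bigl(|\nabla U|^{p}+J^{\frac{p}{p-k+2}}\Bigr).
$$
Since $\tfrac{p}{p-k+2} \leq s$, this is at most $c(\Lambda)$. As (\ref{wild}) holds for every $\theta$, we conclude that $\delta \leq c(\Lambda)$.
\end{proof}

\begin{lemma}\label{lem:fill}
Let $u \colon S \to \RN$ be Lipschitz with $\mu := \int_S H(\nabla u) \leq \Lambda$. Then $u$ has a Lipschitz extension $w \colon B \to \RN$ with $\int_B H(\nabla w) \leq c(\Lambda)\mu$.
\end{lemma}

\begin{proof}
If $\mu=0$, then $u$ is constant, so let $\mu>0$. We may assume that $u$ is smooth. Indeed, there are smooth, equi-Lipschitz maps $u_\eps$ with $|u_\eps-u| \leq \eps$ and $\int_S H(\nabla u_\eps) \to \mu$, and linear interpolation from $u$ to $u_\eps$ across a shell of width $\eps$ costs $O(\eps)$.

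Let $\kappa := \min\{1,\sqrt{\mu}\}$ and $U(x) := (u(x),\kappa x)$. Then
$$
|\nabla U| \leq |\nabla u|+c\kappa, \qquad |\wedge^{2}\nabla U| \leq c\bigl(1+|\nabla u|+|\wedge^{2}\nabla u|\bigr).
$$
By (H4), (\ref{Psi}) and $s \leq p$, Lemma \ref{lem:width} applies to $U$ and provides $D=c(\Lambda)$. If $[x,y]$ is a shortest great circle arc, then $d(x,y) \leq \pi\fint_{[x,y]}|\nabla U|$. Jensen's inequality, rotation invariance and (\ref{Psi}) yield
\begin{equation}\label{segment}
\int_S\int_S \Psi\bigl(d(x,y)\bigr) \leq c\int_S \Psi(|\nabla U|) \leq c\mu .
\end{equation}
So we can choose $x_* \in S$ such that $\rho := d(x_*,\cdot)$ satisfies $\int_S\Psi(\rho) \leq c\mu$.

Put $y_0 := u(x_*)$. For $i \geq 1$ define a locally constant map $y_i$ on $\{\rho>iD\}$: on each component $O$ let $y_i := u(x_O)$ for some point $x_O \in \partial O$. A shortest path from $x \in O$ to $x_*$ meets $\partial O$ after length $\rho(x)-iD$. Since $u$ is $1$-Lipschitz for $d$, Lemma \ref{lem:width} gives
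\begin{equation}\label{yi}
|u-y_i| \leq \rho-iD+D \quad \text{on } \{\rho>iD\},
\end{equation}
which also holds for $i=0$. Using (\ref{yi}) with index $i-1$ at the points $x_O$, we get $|y_i-y_{i-1}| \leq 2D$ on $\{\rho>iD\}$.

For $x \in S$ and $0 \leq r \leq 1$ let $\tilde\rho(rx) := r\rho(x)$ and
$$
T(rx) := y_0+\sum_{i \geq 1}\bigl(y_i(x)-y_{i-1}(x)\bigr)\min\Bigl\{1,\Bigl(\frac{\tilde\rho(rx)}{D}-i\Bigr)_{+}\Bigr\},
$$
where the $i$-th term is read as zero off $\{\tilde\rho>iD\}$. The sum is finite. Each term is the product of a bounded, locally constant vector on the relatively open set $\{\tilde\rho>iD\}$ and a Lipschitz function that vanishes off this set. Hence $T$ is Lipschitz on $B$. At almost every point at most one term has nonzero gradient, and so
\begin{equation}\label{rankone}
\nabla T=b\otimes\nabla\tilde\rho \ \text{ a.e. in } B, \qquad \nabla(T|_S)=b\otimes\nabla\rho \ \text{ a.e. on } S,
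\end{equation}
with vector fields $b$ satisfying $|b| \leq 2$. Since $|\nabla\tilde\rho(rx)| \leq \rho(x)+|\nabla U(x)|$, the rank-one bound in (\ref{Psi}) gives
\begin{equation}\label{inner}
\int_B H(\nabla T) \leq c\int_S\bigl(\Psi(\rho)+\Psi(|\nabla U|)\bigr) \leq c\mu .
\end{equation}

At points of $S$ where $iD<\rho \leq (i+1)D$ with $i \geq 1$, the value of $T$ lies on the segment $[y_{i-1},y_i]$. Where $\rho \leq D$ it equals $y_0$. Thus $|u-T| \leq 4D$ on $S$ by (\ref{yi}). By (\ref{rankone}), $u-T$ is $3$-Lipschitz for $d$. Let $v := T+\fint_S(u-T)$. Then $|u-v| \leq 8D$ on $S$, and Jensen's inequality with (\ref{segment}) gives
\begin{equation}\label{uv}
\int_S|u-v|^{2} \leq c(\Lambda)\int_S\Psi(|u-v|) \leq c(\Lambda)\mu .
\end{equation}
Finally, for $x \in S$ define
$$
w(rx) := \begin{cases} v(2rx) & \text{if } 0 \leq r \leq \tfrac12,\\ (2r-1)u(x)+(2-2r)v(x) & \text{if } \tfrac12 \leq r \leq 1.\end{cases}
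$$
The inner ball contributes at most $c\mu$ by (\ref{inner}). At almost every point of $S$ we have $|\nabla v\,\tau| \leq 2|\nabla U\,\tau|$ for all tangent vectors $\tau$. So $\nabla (v|_S)$ is the composition of $\nabla U$ with a linear map of norm at most $2$. It follows that in the outer shell
$$
\nabla w(rx)=L_1\nabla u(x)L_2+\xi, \qquad \|L_1\|,\|L_2\| \leq c, \qquad |\xi| \leq c\bigl(\kappa+|u(x)-v(x)|\bigr) \leq c(\Lambda).
$$
By (\ref{WH}) and (\ref{uv}), the shell contributes at most $c(\Lambda)\mu$.
\end{proof}
\bigskip

\noindent
\textbf{A nonlinear cut-off.}
The constant in Lemma \ref{lem:fill} depends on $\Lambda$. We therefore need a triangulation in which every simplex is good, and not only the average one.

\begin{lemma}\label{lem:tri}
Let $\Theta \geq 0$ be a bounded Borel function on $\Rn$. There is a triangulation of $\Rn$ with the following properties. Each simplex $\sigma$, of any dimension, has diameter at most $n$ and is $c$-bi-Lipschitz equivalent to the closed unit ball of that dimension. The $1$-neighbourhoods $\sigma^{*}$ of the simplices have overlap at most $c$, and
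\begin{equation}\label{tri}
\fint_{\sigma}\Theta \leq c\int_{\sigma^{*}}\Theta\,\dd x .
\end{equation}
For a vertex, the left-hand side is the value of $\Theta$ there.
\end{lemma}

\begin{proof}
Start from the standard triangulation with vertex set $\mathbb{Z}^n$. Move the vertices independently, each uniformly within the ball of radius $\beta$ around it. If $\beta=\beta(n) \leq \tfrac14$ is small, the induced piecewise affine map differs from the identity by a $\tfrac12$-Lipschitz map. Every outcome is then a triangulation with the stated geometric properties.

Let $X_\sigma$ be the left-hand side of (\ref{tri}). A point of $\sigma$ with prescribed barycentric coordinates has one coordinate at least $\tfrac{1}{n+1}$, and so its distribution has density at most $c$. Hence $\mathbb{E}X_\sigma$ is at most $c$ times the integral of $\Theta$ over the $\beta$-neighbourhood of the original simplex. That neighbourhood lies in $\sigma^*$ for every outcome.

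Now fix the vertices one after another. Each vertex belongs to at most $n_0=n_0(n)$ simplices. By Markov's inequality it can be placed so that, for all of these, the conditional expectation of $X_\sigma$ given the vertices fixed so far grows by a factor of at most $2n_0$. The other conditional expectations do not change. In the end $X_\sigma \leq (2n_0)^{n+1}\mathbb{E}X_\sigma$ for every $\sigma$.
\end{proof}

\begin{proposition}\label{prop:cut}
Let $r,h>0$, let $A := B_{r+h}\setminus\overline{B}_r$, and let $u \colon \overline{B}_{r+h} \to \RN$ be smooth. Put $\Theta := \bigl(H(\nabla u)+E(u/h)\bigr)\one_A$ and assume that
\begin{equation}\label{morrey}
\int_{B_h(x)}\Theta \leq \Lambda h^{n} \quad \forall x \in \Rn .
\end{equation}
Then there are Lipschitz maps $\varphi,\psi \colon B_{r+h} \to \RN$ with $(\varphi,\psi)=(u,0)$ on $B_r$, with $(\varphi,\psi)=(0,u)$ near $\partial B_{r+h}$, and with
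$$
\int_A\bigl(H(\nabla\varphi)+H(\nabla\psi)\bigr)\,\dd x \leq c(\Lambda)\int_A\Theta\,\dd x .
$$
\end{proposition}

\begin{proof}
By the scaling $u \mapsto u(t\,\cdot)/t$ we may assume $h=4(n+1)$. Take the triangulation of Lemma \ref{lem:tri}. Call a vertex inner if it lies in $B_{r+h/2}$, and outer otherwise. Call a simplex mixed if it has vertices of both kinds. If $\sigma$ is a face of a mixed simplex, then $\sigma^{*} \Subset A$, and $\int_{\sigma^*}\Theta \leq c\Lambda$ by (\ref{morrey}).

Set $\psi := 0$ on the simplices with only inner vertices, and $\psi := u$ on those with only outer vertices. These two subcomplexes are disjoint. The first covers $B_r$, and the second covers a neighbourhood of $\partial B_{r+h}$. We extend $\psi$ to the mixed simplices by induction on the dimension, so that on all their faces $\sigma$ it is Lipschitz and satisfies
\begin{equation}\label{induct}
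\int_{\sigma}H\bigl(\nabla(\psi|_{\sigma})\bigr) \leq c(\Lambda)\int_{\sigma^{*}}\Theta\,\dd x .
\end{equation}
On faces that are not mixed this follows from (\ref{tri}). On a mixed edge with outer vertex $x$, let $\psi$ be affine. By (\ref{tri}), $E(u(x)/h) \leq c\int_{\sigma^*}\Theta \leq c\Lambda$. Hence $|u(x)| \leq c(\Lambda)$, and the left-hand side of (\ref{induct}) is at most $c(\Lambda)|u(x)|^{2} \leq c(\Lambda)E(u(x)/h)$, as required.

On a mixed simplex $\sigma$ of dimension at least two, $\psi$ is already defined and Lipschitz on $\partial\sigma$. Its energy there is at most $c(\Lambda)\int_{\sigma^*}\Theta \leq c(\Lambda)$. We extend it by Lemma \ref{lem:fill}, which by (\ref{WH}) carries over to $\sigma$ under a bi-Lipschitz change of variables. This completes the induction.

Summing (\ref{induct}) over the mixed $n$-simplices gives the bound for $\psi$, since $H(\nabla\psi) \leq \Theta$ almost everywhere on the rest of $A$. To obtain $\varphi$, exchange the roles of inner and outer vertices.
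\end{proof}
\bigskip

\noindent
\textbf{Decay of the excess.}
Given a smooth map $u$ on a closed ball $\overline{B}_R$, an affine map $a$ and an integer $K \geq 1$, we write
\begin{equation}\label{Theta}
h := \frac{R}{2K}, \qquad \Theta := \Bigl(H(\nabla u-\nabla a)+E\Bigl(\frac{u-a}{h}\Bigr)\Bigr)\one_{B_R}.
\end{equation}

\begin{lemma}\label{lem:hybrid}
Let $u$ be $\eta$-minimal on $B_R$, let $|\nabla a| \leq m$, and assume that (\ref{morrey}) holds for $h$ and $\Theta$ as in (\ref{Theta}). Then
$$
\int_{B_{R/2}}H(\nabla u-\nabla a)\,\dd x \leq \frac{c(m,\Lambda)}{K}\int_{B_R}\Theta\,\dd x+c(m)\eta .
$$
\end{lemma}

\begin{proof}
Divide $B_R\setminus B_{R/2}$ into $K$ annuli of width $h$. One of them, $A=B_{r+h}\setminus\overline{B}_r$, carries at most the fraction $1/K$ of $\int\Theta$. Apply Proposition \ref{prop:cut} to $\tilde u := u-a$ on this annulus, and write $G=G_{\nabla a}$. Then
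$$
\int_{B_{r+h}}G(\nabla\varphi)=\int_{B_{r+h}}\bigl(G(\nabla\tilde u)-G(\nabla\psi)\bigr)+\int_A\bigl(G(\nabla\varphi)+G(\nabla\psi)-G(\nabla\tilde u)\bigr).
$$
Since $\psi-\tilde u$ has compact support, the first integral on the right equals $\I[u,B_{r+h}]-\I[a+\psi,B_{r+h}]$, which is at most $\eta$. By (\ref{G}), the second is at most $c(m,\Lambda)\int_A\Theta$, and the left-hand side is at least $c(m)^{-1}\int_{B_{R/2}}H(\nabla\tilde u)$.
\end{proof}

\begin{proposition}\label{prop:decay}
For $m>0$ and $\alpha \in (0,1)$ there are $\tau,\eps_0 \in (0,1)$ and $c_0>0$ with the following property. Let $0<\eps \leq \eps_0$ and $|z| \leq m$. Let $u$ be smooth on $\overline{B}_R$ and $(\eps_0\eps^{2}R^{n})$-minimal on $B_R$, with $\fint_{B_R}H(\nabla u-z) \leq \eps^{2}$. Then there is $z' \in \mm$ such that
$$
|z'-z| \leq c_0\eps \quad \text{and} \quad \fint_{B_{\tau R}}H(\nabla u-z')\,\dd x \leq \tau^{2\alpha}\eps^{2}.
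$$
\end{proposition}

\begin{proof}
In this proof constants may depend on $m$. We scale to the unit ball $B_1$. The numbers $c_0$ and $\tau$ are fixed below in terms of $m$, $\alpha$ and $F$ alone. If no $\eps_0$ works, there are $\eps_i \to 0$, matrices $z_i \to z$ and $o(\eps_i^2)$-minimal maps $u_i$ that satisfy the hypotheses but not the conclusion.

\textit{Step 1. Compactness.} Let $a_i$ be the affine map with gradient $z_i$ for which $v_i := (u_i-a_i)/\eps_i$ has mean zero. Write $\nabla v_i=f_i+g_i$, where $f_i := \nabla v_i\one_{\{|\nabla u_i-z_i|\leq 1\}}$. Then $\|f_i\|_{\LL^2} \leq c$, and $\|g_i\|_{\LL^1} \leq c\eps_i$ by (\ref{Psi}). Along a subsequence, $f_i \rightharpoonup f$ in $\LL^2$.

The Sobolev representation formula gives $v_i=Pf_i+Pg_i$, where $P$ is an integral operator with kernel bounded by $c|x-y|^{1-n}$. This operator is compact on $\LL^2$, and bounded from $\LL^1$ to $\LL^{\sigma}$ for $\sigma=\tfrac{n+1}{n}$. Hence $Pf_i \to v := Pf$ in $\LL^2$, $\|Pg_i\|_{\LL^{\sigma}} \leq c\eps_i$, and $\nabla v=f$. Since $E(y+y') \leq c(|y|^{2}+|y'|^{\sigma})$, we have for each fixed $h>0$
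\begin{equation}\label{strong}
\eps_i^{-2}\int_{B_1}E\Bigl(\frac{\eps_i(v_i-v)}{h}\Bigr)\dd x \leq c(h)\bigl(\|Pf_i-v\|_{\LL^2}^{2}+\eps_i^{2\sigma-2}\bigr) \to 0 .
\end{equation}

\textit{Step 2. Linearization.} Let $\varphi \in \CC^{\infty}_{c}(B_1,\RN)$ and $G_i := G_{z_i}$. Comparing $u_i$ with $u_i+\eps_i\varphi$ gives
$$
\int_{B_1}\bigl(G_i(\eps_i\nabla v_i+\eps_i\nabla\varphi)-G_i(\eps_i\nabla v_i)\bigr)\,\dd x \geq -o(\eps_i^{2}).
$$
On $Z_i := \{|\eps_i\nabla v_i|>\eps_i^{1/4}\}$ we have $1 \leq W(\eps_i\nabla v_i) \leq \eps_i^{-1/2}H(\eps_i\nabla v_i)$. So $\Leb(Z_i) \to 0$, and by the bound on $G_i'$ in (\ref{G}) the integral over $Z_i$ is $O(\eps_i^{5/2})$. Off $Z_i$ we have $\nabla v_i=f_i$, and we use that $G_i(\xi)=\tfrac12F''(z)[\xi,\xi]+o(1)|\xi|^{2}$ uniformly for $|\xi| \leq 2\eps_i^{1/4}$. Dividing by $\eps_i^2$ and passing to the limit, we find
$$
\int_{B_1}F''(z)\bigl[\nabla v+\tfrac12\nabla\varphi,\nabla\varphi\bigr]\,\dd x \geq 0 .
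$$
Replacing $\varphi$ by $t\varphi$ and letting $t \to 0^{\pm}$ shows that $\operatorname{div}(F''(z)\nabla v)=0$. The second variation of (\ref{sqc}) gives $\int F''(z)[\nabla\varphi,\nabla\varphi] \geq \ell_m\int|\nabla\varphi|^{2}$. By the interior estimates for elliptic systems with constant coefficients, $|\nabla v|+|\nabla^{2}v| \leq c_0$ on $B_{1/2}$. This defines $c_0$.

\textit{Step 3. Iteration.} Let $b$ be the first order Taylor polynomial of $v$ at $0$. Put $a_i' := a_i+\eps_ib$ and $z_i' := \nabla a_i'$, so that $|z_i'-z_i| \leq c_0\eps_i$. Define
$$
\Gamma(r) := \limsup_{i\to\infty}\eps_i^{-2}\fint_{B_r}H(\nabla u_i-z_i')\,\dd x .
$$
By (\ref{WH}), $\Gamma(\tfrac12) \leq c$. Fix $r \leq \tfrac12$ and $K$, and let $\Theta_i$ be given by (\ref{Theta}) for $u_i$, $a_i'$ and $B_r$. From (\ref{strong}) and the bound $|v-b| \leq c_0r^{2}$ on $B_r$ we get
$$
\limsup_{i\to\infty}\eps_i^{-2}\fint_{B_r}\Theta_i\,\dd x \leq \Gamma(r)+cK^{2}r^{2}.
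$$
In particular $\int\Theta_i \to 0$, so (\ref{morrey}) holds with $\Lambda=1$ for large $i$. Lemma \ref{lem:hybrid}, with $m+1$ in place of $m$, yields
$$
\Gamma(r/2) \leq \frac{c}{K}\Gamma(r)+cKr^{2},
$$
with $c$ independent of $K$ and $r$. Fix $K \geq 8c$. Iteration gives $\Gamma(2^{-l}) \leq c'4^{-l}$ for all $l \geq 1$, with $c'$ depending only on $m$ and $F$. Choose $\tau=2^{-l}$ such that $c'\tau^{2}<\tau^{2\alpha}$. Then the conclusion holds for $u_i$ and $z_i'$ when $i$ is large, a contradiction.
\end{proof}

Energy can concentrate along a generating sequence, so (\ref{small}) does not follow from differentiating $D\bar u$. For this step we use Lemma \ref{lem:hybrid} with large $\Lambda$. The next lemma supplies its hypothesis, by blow-up in the manner of \textsc{Fonseca \& M\"uller} \cite{FMu}.

\begin{lemma}\label{lem:points}
Let $u_j \in \CC^{\infty}(\Omega,\RN)$ converge to $u$ in $\LL^1_{\loc}$, and let $(1+F(\nabla u_j))\Leb$ converge locally weakly$^*$ to a Radon measure $\nu$. For almost every $x_0 \in \Omega$ there are $\Lambda<\infty$ and an affine map $a$, with $\nabla a=\nabla u(x_0)$, such that the following holds. For each $K$, all $R<R_0(x_0,K)$ and all $j>j_0(x_0,K,R)$, the function $\Theta_j$ given by (\ref{Theta}) for $u_j$, $a$ and $B_R(x_0)$ satisfies (\ref{morrey}).
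\end{lemma}

\begin{proof}
We have $u \in \BV_{\loc}$. By the differentiation theorem for measures and the approximate differentiability of $\BV$ maps \cite[Theorem 3.83]{AFP}, for almost every $x_0$ there are $\vartheta<\infty$ and an affine map $a$ with $\nabla a=\nabla u(x_0)$ such that
$$
|\nu-\vartheta\Leb|(B_R(x_0))=o(R^{n}), \qquad \int_{B_R(x_0)}|u-a|\,\dd x=o(R^{n+1}).
$$
Fix $K$. Every ball of radius $h$ that meets $B_R(x_0)$ lies in one of finitely many closed balls $\overline{B}_{2h}(x_l) \subset B_{3R}(x_0)$. On each of these, (\ref{WH}) gives
$$
\limsup_{j\to\infty}\int_{B_{2h}(x_l)}\Theta_j \leq c(|\nabla a|)\,\nu\bigl(\overline{B}_{2h}(x_l)\bigr)+\frac1h\int_{B_R(x_0)}|u-a| \leq c(|\nabla a|)\,\vartheta h^{n}+o(R^{n}).
$$
Since $R=2Kh$, we may take $\Lambda=c(|\nabla a|)\vartheta+1$, which does not depend on $K$.
\end{proof}
\bigskip

\noindent
\textbf{Proofs of the existence and regularity results.}

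\begin{proof}[Proof of Theorem \ref{thm:main}]
\textit{Step 1. Regularity under small excess.} Fix $\alpha \in (0,1)$. Take $\tau$, $\eps_0$ and $c_0$ from Proposition \ref{prop:decay} for $m+1$ and $\alpha$, and choose $\eps=\eps(m,\alpha) \leq \eps_0$ with $c_0\eps \leq 1-\tau^{\alpha}$. Suppose that $|z| \leq m$ and that, along a subsequence,
\begin{equation}\label{small2}
\fint_{B_r(x_0)}H(\nabla u_j-z)\,\dd x \leq 2^{-n}\eps^{2}.
\end{equation}
Let $x \in B_{r/2}(x_0)$ and $r_l := \tau^{l}r/2$. For each $l$ and all large $j$ we can apply Proposition \ref{prop:decay} $l$ times, because $\eta_j \to 0$. We obtain matrices $z_{j,l}$ with $|z_{j,l}| \leq m+1$ and
\begin{equation}\label{iter}
\fint_{B_{r_l}(x)}H(\nabla u_j-z_{j,l}) \leq \tau^{2\alpha l}\eps^{2}.
\end{equation}
By (\ref{Psi}) and Jensen's inequality, the mean of $|\nabla u_j-z_{j,l}|$ over this ball is at most $c\tau^{\alpha l}$. So every limit point $z_l$ of $(z_{j,l})_j$ satisfies
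$$
|D\bar u-z_l\Leb|(B_{r_l}(x)) \leq c\tau^{\alpha l}r_l^{n}.
$$
Thus $|D\bar u|$ has bounded upper density at every point of $B_{r/2}(x_0)$, and is absolutely continuous there. By Campanato's criterion, $\bar u$ is $\CC^{1,\alpha}_{\loc}$ on $B_{r/2}(x_0)$.

Let $Z \subset B_{r/2}(x_0)$ be compact. For $x \in Z$ and large $l$, the last estimate and the H\"older continuity of $\nabla\bar u$ give $|\nabla\bar u-z_l| \leq C\tau^{\alpha l}$ on $B_{r_l}(x)$, with $C$ independent of $x$ and $l$. By (\ref{WH}) and (\ref{iter}),
$$
\limsup_{j\to\infty}\fint_{B_{r_l}(x)}H(\nabla u_j-\nabla\bar u) \leq C\tau^{2\alpha l}.
$$
Cover $Z$ by finitely many such balls with bounded overlap, and let $l \to \infty$. We find that, along the subsequence,
\begin{equation}\label{conv}
\int_Z H(\nabla u_j-\nabla\bar u)\,\dd x \to 0 .
\end{equation}
Let $\varphi$ be Lipschitz and supported in $Z$. Then $F(\nabla u_j+\nabla\varphi) \leq C(1+H(\nabla u_j-\nabla\bar u))$ on $Z$. By (\ref{conv}) and Vitali's theorem, $\int_ZF(\nabla u_j+\nabla\varphi) \to \int_ZF(\nabla\bar u+\nabla\varphi)$, and likewise without $\varphi$. Hence $\bar u$ has the asserted minimality property.

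Choose $\eps_m$ so that (\ref{small}) implies (\ref{small2}) for $\alpha=\tfrac12$. By (\ref{conv}) and the continuity of $\nabla\bar u$, condition (\ref{small2}) then holds for any given $\alpha$, with $m+1$ in place of $m$, on small balls around each point of $B_{r/2}(x_0)$. This proves the first assertion.

\textit{Step 2. The excess is small almost everywhere.} Pass to a subsequence to which Lemma \ref{lem:points} applies. Let $x_0$, $a$ and $\Lambda$ be as in that lemma, and put $z := \nabla a$ and $m := |z|+1$. By covering, (\ref{morrey}) implies $\int\Theta_j \leq c\Lambda R^{n}$. Lemma \ref{lem:hybrid} therefore gives
$$
\limsup_{R\to0}\,\limsup_{j\to\infty}\fint_{B_{R/2}(x_0)}H(\nabla u_j-z)\,\dd x \leq \frac{c(m,\Lambda)}{K}
$$
for every $K$. So the left-hand side is zero, and (\ref{small}) holds for small $r$.

Let $\Omega\setminus\Sigma_{\bar u}$ be the union of the corresponding balls $B_{r/2}(x_0)$. On this set $\bar u$ is a $\CC^{1,\alpha}_{\loc}$ solution of the Euler-Lagrange system, which satisfies the strict Legendre-Hadamard condition. If $F$ is $\CC^\infty$, then $\bar u$ is smooth there by difference quotients and Schauder estimates \cite[Chapter 6]{Mo}.
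\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Condition (\ref{power}) implies (H2). Only the case $n=3$, $N \geq 2$ needs an argument. If $N=2$ we omit the third coordinates below, since $\lambda_3=0$. If some $a \in \mathcal{A}$ has $a_1 \geq 1$ and $a_2 \geq 1$, then (H4) holds. Assume that there is no such $a$.

Let $\sigma_1>\sigma_2>\sigma_3>0$ be such that $a\cdot\sigma$ has a unique maximizer $a \in \mathcal{A}$. The same $a$ is then the maximizer for all nearby $\sigma$. Suppose that $a_j>0$ for some $j \geq 2$. Fix $i \in \{1,2\}$ and a small $\delta>0$. For $t>1$, take the diagonal matrix with entries $t^{\sigma_1},t^{\sigma_2},t^{\sigma_3}$, replace its $i$-th entry by $y$, and let $\chi(y)$ be the value of $1+F$ at the result. Then $\chi$ is convex, and
$$
\chi(t^{\sigma_i}) \approx t^{a\cdot\sigma}, \qquad \chi(t^{\sigma_i+\delta}) \approx t^{a\cdot\sigma+\delta a_i}, \qquad \chi(0) \leq c\,t^{a\cdot\sigma-\delta a_j}.
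$$
The last bound holds because $i \leq j$, so that for $y=0$ the ordered singular values are dominated by those with exponents $\sigma-\delta e_j$. For large $t$ we have $\chi(0) \leq \tfrac12\chi(t^{\sigma_i})$, and convexity gives $\chi(t^{\sigma_i+\delta}) \geq \tfrac12t^{\delta}\chi(t^{\sigma_i})$. Hence $a_1 \geq 1$ and $a_2 \geq 1$, contrary to assumption.

So for a dense set of $\sigma$ the maximizer has the form $(a_1,0,0)$. Let $\bar p$ be the largest number with $(\bar p,0,0) \in \mathcal{A}$. By continuity, $a\cdot\sigma \leq \bar p\sigma_1$ for all $a \in \mathcal{A}$ and all $\sigma_1 \geq \sigma_2 \geq \sigma_3 \geq 0$. Taking $\sigma_i=\log(1+\lambda_i)$ shows that $1+F(z) \approx (1+|z|)^{\bar p}$. Then $H(\zeta) \approx \Psi(|\zeta|)$ for all $\zeta$. In this case Lemma \ref{lem:fill} holds with $w(rx) := ru(x)+(1-r)\fint_Su$, by (\ref{segment}) and Jensen's inequality. As (H4) was used nowhere else, the proof of Theorem \ref{thm:main} applies.
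\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:relax}]
By (\ref{1q}), $\I[\cdot,\omega]$ is continuous on $\WW^{1,q}(\omega,\RN)$ for open $\omega \subset \Omega$. The Meyers-Serrin construction thus lets us take $u_j \in \CC^{\infty}(\Omega,\RN)$ in the definitions of $\Fb_g$ and $\Fb$. By a diagonal argument, both infima are attained when finite.

(a) We have $\Fb_g \geq \inf_{\WW^{1,q}_g}\I[\cdot,\Omega]$, with equality exactly at the $\LL^1$ limits of minimizing sequences. Such limits exist in $\BV$, by (\ref{1q}) and compactness applied to the extensions of $u_j-g$ by zero. A smooth minimizing sequence generates its limit as a relaxed minimizer.

(b) Let $(u_j)$ be a smooth sequence that attains $\Fb[\bar u]$. If the claim fails, there are a ball $B \Subset \Omega$, a number $\eta>0$ and, for infinitely many $j$, Lipschitz maps $\varphi_j$ supported in $B$ with $\I[u_j+\varphi_j,\Omega] \leq \I[u_j,\Omega]-\eta$. By (\ref{1q}), a subsequence of $(u_j+\varphi_j)$ converges in $\LL^1_{\loc}$ to some $w \in \BV_{\loc}$ that equals $\bar u$ off $B$. Then $\Fb[w] \leq \Fb[\bar u]-\eta$, a contradiction.

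(c) The first inequality is clear. Let $(u_j)$ be a smooth sequence that attains $\Fb[u]<\infty$, and pass to a subsequence to which Lemma \ref{lem:points} applies. In the notation of that lemma, let $z=\nabla a$ and $A=B_R(x_0)\setminus\overline{B}_{R-h}(x_0)$. By covering, $\int_A\Theta_j \leq c\Lambda R^{n}/K$. Let $\varphi_j$ be the compactly supported map that Proposition \ref{prop:cut} provides for $u_j-a$ on $A$. Quasiconvexity and (\ref{WH}) give
$$
F(z)\Leb(B_R) \leq \int_{B_R(x_0)}F(z+\nabla\varphi_j)\,\dd x \leq \I[u_j,B_R(x_0)]+\frac{c(|z|,\Lambda)}{K}R^{n}.
$$
Divide by $\Leb(B_R)$ and let $j \to \infty$, then $R \to 0$, and then $K \to \infty$. The density of $\nu$ is thus at least $1+F(\nabla u)$ almost everywhere. Since $\nu(\Omega) \leq \Leb(\Omega)+\Fb[u]$, the second inequality follows. For $u \in \WW^{1,q}_g$, the constant sequence gives $\Fb_g[u] \leq \I[u,\Omega]$.
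\end{proof}
\bigskip

\noindent
\textbf{Minimizers without regular points.}
Put $k := n-1$ and write $x=(x',x_n)$. For $z \in \mm$, let $M_i(z)$ be the minor formed from the first $k$ rows and all columns except the $i$-th. Let $(a_l)_{l\geq1}$ be dense in $B'$. For $\beta \in (0,1)$ and numbers $\delta_l \in (0,1]$, define the convex function
$$
\psi(x') := \tfrac12|x'|^{2}+\sum_{l\geq1}2^{-l}\delta_l|x'-a_l|^{2-\beta}.
$$
Its Hessian belongs to $\LL^{t}_{\loc}(\R^k)$ whenever $1 \leq t<k/\beta$.

\begin{lemma}\label{lem:lines}
Let $\sigma>1$ and $k\beta>1+k/\sigma$. Let $g \in \WW^{1,k}(\Omega_0,\RN)$ have $\nabla\psi(x')$ as its first $k$ components. If $u \in \WW^{1,k}_{g}(\Omega_0,\RN)$ and $M_i(\nabla u) \in \LL^{\sigma}(\Omega_0)$ for all $i \leq k$, then $u$ is nowhere Lipschitz.
\end{lemma}

\begin{proof}
Extend the first $k$ components of $u$ by $\nabla\psi(x')$ for $x_n<0$. The extension is of class $\WW^{1,k}$ on $B'\times(-1,1)$. By Piola's identity, the field with components $(-1)^{i}M_i(\nabla u)$ is divergence free there. For $\zeta \in \CC^{\infty}_{c}(B')$ and almost every $t \in (0,1)$ it follows that
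$$
\int_{B'}\zeta\det\nabla^{2}\psi\,\dd x' \leq \int_{B'}\zeta\,M_n(\nabla u(x',t))\,\dd x'+\sum_{i\leq k}\int_{\Omega_0}|\nabla\zeta|\,|M_i(\nabla u)|\,\dd x .
$$
Suppose that $u$ is Lipschitz on a nonempty open set. That set contains a cylinder $B'_{r_0}(a_l)\times(t_1,t_2)$. For $2r<r_0$, take $\zeta$ supported in $B'_{2r}(a_l)$ with $0 \leq \zeta \leq 1$, $\zeta=1$ on $B'_r(a_l)$ and $|\nabla\zeta| \leq 2/r$, and take $t \in (t_1,t_2)$. All terms in $\psi$ are convex, and so $\det\nabla^{2}\psi \geq c_l|x'-a_l|^{-k\beta}$ with $c_l>0$. By H\"older's inequality,
$$
r^{k-k\beta} \leq C\bigl(r^{k}+r^{k-1-k/\sigma}\bigr)
$$
with $C$ independent of $r$. This fails for small $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
(a) Since $k<p<k^{2}$, we can choose $\beta \in (1/k,k/p)$ and then an even integer $\sigma$ with $k\beta>1+k/\sigma$. Let $\delta_l=1$, $g(x) := (\nabla\psi(x'),0)$ and
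$$
F(z) := (1+|z|^{2})^{p/2}+\sum_{i\leq k}M_i(z)^{\sigma}.
$$
This integrand has the stated properties, and $g \in \WW^{1,p}$. The minors $M_1,\dots,M_k$ vanish on gradients of maps that do not depend on $x_n$. Mollifying $\psi$ therefore shows that $\Fb[g]<\infty$. By coercivity and the weak continuity of minors, $\Fb[w]<\infty$ implies $w \in \WW^{1,p}$ and $\I[w,\Omega_0] \leq \Fb[w]$. Both functionals are coercive and sequentially weakly lower semicontinuous on $\WW^{1,p}_g$, so both attain a finite minimum. Lemma \ref{lem:lines} applies to all their minimizers, and Proposition \ref{prop:relax}(b) applies to those of $\Fb$.

(b) Now $k=2$. Let $\beta=\tfrac35$ and $\sigma=12$, so that $2\beta>1+2/\sigma$ and $\nabla^{2}\psi \in \LL^{3}_{\loc}$. Put
$$
b_l(x') := \min\Bigl\{1,\ \bigl(2^{l}|x'-a_l|\bigr)^{2^{-l}},\ \delta_l^{-1}|x'-a_l|^{\beta}\Bigr\}, \qquad b := \inf_l b_l .
$$
The minimum of the first two entries has Dirichlet integral $2^{-l}\pi$. As $\delta_l \to 0$, the third entry is the smallest only on a disc that shrinks to $a_l$, and its Dirichlet integral over that disc tends to zero. So we can fix $\delta_l$ such that $\int|\nabla b_l|^{2} \leq 2^{2-l}$ and $b_l=1$ off the disc of radius $2^{-l}$ around $a_l$. Then $b \in \WW^{1,2}(B')$. Moreover $|\nabla\log b_l| \leq |x'-a_l|^{-1}$, so the norms of $\log b_l$ in $\WW^{1,3/2}(\R^2)$ are summable. Hence $\log b \in \WW^{1,3/2}(B')$, and $0<b \leq 1$ almost everywhere. By construction, $|\nabla^{2}\psi| \leq c/b$.

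Let $g(x) := (\nabla\psi(x'),\,b(x')x_3)$. This map is bounded and belongs to $\WW^{1,2}$. It is injective off a null set, because $\psi$ is strictly convex. We have
\begin{gather*}
|\partial_1g\times\partial_3g|+|\partial_2g\times\partial_3g| \leq c\,b\,|\nabla^{2}\psi| \leq c, \qquad b \leq \det\nabla g \leq |\nabla^{2}\psi|^{2},\\
|\partial_1g\times\partial_2g| \leq c\bigl(|\nabla^{2}\psi|^{2}+|\nabla\log b|\bigr) \in \LL^{3/2}.
\end{gather*}
Thus $\I[g,\Omega_0]<\infty$. A polyconvex stored energy that is bounded below by $|z|^{2}+|\cof z|^{3/2}$ attains its minimum in every Dirichlet class containing a map of finite energy; see \cite{MQY} and \cite[Theorem 2.2]{Ball2}. Finally, $|M_1(z)| \leq |ze_2\times ze_3|$ and $|M_2(z)| \leq |ze_1\times ze_3|$, so Lemma \ref{lem:lines} applies to every minimizer.
\end{proof}

\end{document}
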